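\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IA}{\mathbb A}
\newcommand{\IK}{\mathbb K}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\nc}{\mathrm{nc}}
\newcommand{\Gal}{\mathrm{Gal}}
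\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}

\begin{document}
\title[Minimal isotropy and partial desingularization]
{Minimal isotropy and finite lists of singularities in partial desingularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A variety of characteristic zero can be resolved by a normal crossings orbifold, without changing its normal crossings locus. We construct such an orbifold with the least possible isotropy over every point: the isotropy groups are subquotients of the local monodromy groups of the branches. This determines exactly which groups are needed in dimension $n$; their orders are at most $60^{(n+1)/13}$, a bound attained whenever $13$ divides $n+1$. We also find, in every dimension, a finite list of singularities including normal crossings, such that all other singularities can be removed without modifying any singularity in the list. Such lists were known in dimension at most three.
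\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Overview}
Let $X$ be a variety of dimension $n$ over an algebraically closed field $\IK$ of characteristic zero, and let $X^\nc$ be its normal crossings (nc) locus. In general, no proper birational morphism of varieties preserves $X^\nc$ and leaves only normal crossings. The reason, given by Koll\'ar \cite[\P 8]{Ko}, is monodromy: a loop in the $w$-axis exchanges the two branches of $z^2=wx^2$.

Koll\'ar asked for the smallest class $\cS$ of singularities that has to be admitted. Bierstone and Milman \cite[Questions 1.8, 1.12]{BMmin} formulated two versions of the problem. In both, $\cS$ includes normal crossings, and one wants a modification $X'\to X$ with singularities in $\cS$. In the first version, it should be an isomorphism over $X^\nc$. In the second, it should be an isomorphism over the entire locus $X^{\cS}$ of singularities in $\cS$. Finite lists of hypersurface singularities were found for both versions when $n\le3$ \cite{BMmin}, \cite{BLM}, and for the first when $n=4$ \cite{BBR}.

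Belotto da Silva and Bierstone \cite[Thm.\,1.13]{BB} proved that, in any dimension, $X$ can be resolved by an nc \emph{orbifold}, preserving $X^\nc$. The underlying variety has singularities from a finite list of quotients of normal crossings by abelian groups. Functorial orbifold resolutions are due to W{\l}odarczyk \cite{W} and to Abramovich and Temkin \cite{AT}; see also \cite{BBB}. We strengthen the theorem of \cite{BB} in three ways.

\smallskip\noindent
(1) For each $X$, we find an nc orbifold whose isotropy is the least possible over every point of $X$ (Theorem \ref{thm:min}). The only obstruction to reducing the isotropy is Koll\'ar's. The closest earlier statement is \cite[Cor.\,1.3.3]{AT}, which we discuss in Example \ref{ex:prod}.

\smallskip\noindent
(2) We determine the groups that are needed in dimension $n$, and give a sharp bound on their orders (Corollary \ref{cor:list}).

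\smallskip\noindent
(3) We give a finite list for the second version of the problem, in every dimension (Theorem \ref{thm:closed}). As a consequence, neither version has a smallest solution in dimension three, if arbitrary proper birational morphisms are allowed (Corollary \ref{cor:nosmallest}).

\smallskip
Like those of \cite[Thm.\,1.13]{BB}, our singularities need not be hypersurface singularities. We use partial quotients of orbifolds in addition to weighted blowings-up. The construction in (1) is equivariant, but we do not claim that it commutes with open embeddings. We do not treat analytic varieties.

\subsection{Local monodromy and minimal isotropy}\label{subsec:min}
A \emph{variety} is a reduced separated scheme of finite type over $\IK$, of pure dimension $n$. An \emph{orbifold} is a Deligne--Mumford stack with the same properties, whose isotropy groups $G_x$ are trivial on a dense open set. Points are closed points unless we say otherwise.

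An orbifold $\cX$ is \emph{nc} if it is \'etale locally isomorphic to $\{z_1\cdots z_k=0\}\subset\IA^{n+1}$. Then $G_x$ acts on the set $B_x$ of branches at $x$. The \emph{stratum} $S_k(\cX):=\{x: |B_x|=k\}$ is smooth of dimension $n+1-k$. A \emph{boundary} $E$ is an ordered list of Cartier divisors $E_j$ (its \emph{components}, not necessarily connected) such that, in suitable \'etale coordinates $(z,t,y)$ at any point, the components through that point are given by distinct coordinates $t_j$.

Let $U$ be a dense open subset of $X^\nc$. An \emph{nc model} of $(X,U)$ is an nc orbifold $\cX$ with a proper birational morphism $\cX\to X$ that is an isomorphism over $U$. It is \emph{prepared} if it has a boundary $E$ with $\cX\setminus E=U$. In that case, $U$ is dense in every stratum.

\begin{definition}\label{def:mono}
Let $K$ be the function field of an irreducible component of $S_k(U)$. The normalization of $U$ induces an \'etale covering of this component, of degree $k$. So $\Gal(\overline K/K)$ acts on the set $B$ of branches at the geometric generic point. Let $v$ be a valuation of $\overline K$ over $\IK$, with residue field $\IK$ and centre $a\in X$. Let $I_v\subset\Gal(\overline K/K)$ be its inertia group, i.e., the stabilizer of its valuation ring. The image $A$ of $I_v$ in $\Sym(B)$ is a \emph{local monodromy group}, and $(A,B)$ is a \emph{monodromy pair} of $(X,U)$ at $a$.

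Given finite groups $G,G'$ acting on sets $B,B'$, we write $(G',B')\preceq(G,B)$ if there are a subgroup $H\subset G$, a surjective homomorphism $H\to G'$, and an $H$-equivariant injection $B'\to B$. This relation is transitive.
\end{definition}

\begin{theorem}\label{thm:min}
Let $X$ be a variety and $U$ a dense open subset of $X^\nc$. Then $(X,U)$ has a prepared nc model $\cX$, with coarse space projective over $X$, such that:
\begin{enumerate}
\item if $x\in\cX$ lies over $a\in X$, then $(G_x,B_x)\preceq(A,B)$ for some monodromy pair $(A,B)$ at $a$;
\item the isotropy is trivial outside a closed set of codimension at least two;
\item every automorphism of $(X,U)$ lifts to $\cX$, preserving each component of the boundary.
\end{enumerate}
Conversely, for any nc model of $(X,U)$ and any monodromy pair $(A,B)$ at $a$, there is a point $x^*$ of that model over $a$ with $(A,B)\preceq(G_{x^*},B_{x^*})$.
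\end{theorem}

Thus every isotropy group of $\cX$ is a subquotient of an isotropy group of any other nc model, over the same point of $X$. By (2), the singularities of the coarse space of $\cX$ are of the following kind.

\begin{definition}\label{def:small}
Let $G$ be a finite group acting linearly on $\IA^{n+1}$ and preserving $V=\{z_1\cdots z_k=0\}$. The action is \emph{small} if no $g\ne1$ fixes pointwise a divisor of $V$, or the stratum $\{z=0\}$. The singularity of $V/G$ at the origin, up to \'etale equivalence, is then called a \emph{small quotient}. We allow $G=1$.
\end{definition}

For a finite abelian group $A$, let $r(A)$ be the least number of generators. Let $\ell(A)$ be the sum of the orders of the factors, in a decomposition of $A$ into nontrivial cyclic groups of prime power order. For $1\le p\le n+1$, set
\[
\cA_{n,p}:=\{A:\ \ell(A)\le p,\ \ \ell(A)+r(A)\le n+1\}.
\]
Let $X^{\nc(p)}$ denote the locus of nc points with at most $p$ branches.

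\begin{corollary}\label{cor:list}
\begin{enumerate}
\item Every variety $X$ of dimension $n$ has a projective birational modification that preserves $X^{\nc(p)}$, and whose singularities are small quotients with $k\le p$ and $G\in\cA_{n,p}$.
\item For every $A\in\cA_{n,p}$, there is a hypersurface $X\subset\IA^{n+1}$ such that every nc model of $(X,X^{\nc(p)})$ has an isotropy group with $A$ as a subquotient.
\item Every $A\in\cA_{n,p}$ has order at most $60^{(n+1)/13}$. If $p=n+1=13r$, then equality holds for $A=\IZ_{60}^r$.
\end{enumerate}
\end{corollary}

For example, $\IZ_2$, $\IZ_3$, $\IZ_4$ are first needed in dimensions $2,3,4$, and $\IZ_5$, $\IZ_6$, $\IZ_2^2$ in dimension $5$. By comparison, \cite[Ex.\,4.9]{BB} associates to a group-circulant singularity of order $k$ a group $\mu_{p_1}\times\cdots\times\mu_{p_r}$, whose order can be $k^{n+1-k}$. (The quadratic bound printed there adds the $p_i$ instead of multiplying them. By the corollary, no polynomial bound is possible.)

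\begin{corollary}\label{cor:criteria}
Consider proper birational morphisms of varieties $X'\to X$ that are isomorphisms over $U$.
\begin{enumerate}
\item There is one with $X'$ nc if and only if all local monodromy groups are trivial.
\item There is one where $X'$ has only small quotient singularities and has smooth normalization if and only if $A$ acts freely on $B$, for every monodromy pair $(A,B)$.
\end{enumerate}
\end{corollary}

\begin{example}\label{ex:prod}
It is natural to try to prove Theorem \ref{thm:min} by making every $G_x$ act faithfully on $B_x$. Abramovich and Temkin state that relative destackification achieves this \cite[Def.\,1.3.2, Cor.\,1.3.3]{AT}. Faithfulness at every point is, however, impossible in general.

Consider the threefold $X=\{y(z^2-wx^2)=0\}$, with $U=X^\nc$. The $w$-axis gives a monodromy pair in which $\IZ_2$ acts on three branches by a transposition. By the converse in Theorem \ref{thm:min}, any nc model has a point $q$ and an element $g\in G_q$ that exchanges two branches $z_1=0$, $z_2=0$ and preserves a third. There are at most four branches, so $g$ acts on $B_q$ as a transposition. If the action is faithful, then $g^2=1$. In a linear chart (\S\ref{subsec:charts}), $g$ therefore fixes $v=e+ge$, for any $e\neq0$ on the $z_1$-axis. The point $v$ lies on the third branch but not on the first two. So $g$ is a nontrivial element of $G_v$ acting trivially on $B_v$.
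\end{example}

The example shows the difficulty: the kernel of the action on branches is not closed in the inertia stack, so we cannot divide by it. We will instead blow up to cut the fixed locus of a subgroup of prime order into pieces, and remove only the pieces along which that subgroup never permutes branches.

\begin{remark}\label{rem:embedded}
Theorem \ref{thm:min} implies an embedded version, for a hypersurface $X$ in a smooth variety $Z$. Apply it to $(Z\times0)\cup(X\times\IA^1)$, preserving the complement of $(X\setminus U)\times\IA^1$. Since the preserved set is dense in every stratum, the strict transform of $Z\times 0$ is a smooth orbifold. The other branches cut out on it the strict transform of $X$, as an nc divisor transverse to the boundary. A stratum $S$ of $U$ gives strata $S\times0$ and $S\times\Gm$, whose local monodromy groups are subgroups of those of $S$. So the isotropy groups of the ambient orbifold are again subquotients of the local monodromy groups of $(X,U)$.
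\end{remark}

\subsection{A finite list that is itself preserved}
In the second version of the problem, we have to admit limits of the singularities in our list, then limits of those, and so on. The following theorem shows that finitely many singularities still suffice.

\begin{theorem}\label{thm:closed}
For every $n$, there is a finite list $\cS$ of small quotients of dimension $n$, including all normal crossings, with the following property. For every variety $X$ of dimension $n$, the locus $X^{\cS}$ is open, and there is a projective birational morphism $X'\to X$ which is an isomorphism over $X^{\cS}$, such that $X'=(X')^{\cS}$.

Moreover, $\cS$ can be chosen to contain any given finite list of small quotients of dimension $n$.
\end{theorem}

The list is given by the inequality \eqref{eq:list} below; its groups need not be abelian, and we do not claim that it is optimal. We do not know whether a list of hypersurface singularities with this property exists for $n\ge4$.

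Bierstone and Milman also ask whether the smallest classes in their two questions exist at all \cite[\S1.1]{BMmin}.

\begin{corollary}\label{cor:nosmallest}
In dimension three, if arbitrary proper birational morphisms are allowed, then neither version of the problem has a solution $\cS$ that is contained in all other solutions.
\end{corollary}

The corollary says nothing about the embedded problem in a smooth ambient variety, or about admissible blowings-up; cf.\ \cite[Rmk.\,1.15]{BMmin}.

Section \ref{sec:blowup} describes the blowings-up that we use. Theorems \ref{thm:min} and \ref{thm:closed} are proved in Sections \ref{sec:min} and \ref{sec:closed}, respectively.

\section{Blowing up normal crossings orbifolds}\label{sec:blowup}

We will use the following three known results.

\smallskip\noindent
(R) \emph{Resolution except for normal crossings} \cite[\S2]{W}; see also \cite[Thm.\,1.3.1]{AT}, \cite[Thm.\,1.13]{BB}. Every orbifold is transformed to an nc orbifold by a canonical finite sequence of weighted blowings-up that preserves its nc locus.

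\smallskip\noindent
(P) \emph{Principalization} \cite{BMfunct}. On a smooth variety with an ordered simple normal crossings divisor, an ideal with nowhere dense zero set becomes a monomial in the divisor after finitely many blowings-up. The centres are smooth, have simple normal crossings with the divisor, and lie over the zero set. The sequence is functorial for \'etale morphisms, so it exists also on smooth Deligne--Mumford stacks.

\smallskip\noindent
(Q) \emph{Partial quotients} \cite[\S2 and Appendix]{ATW}. If $N$ is an open and closed subgroup of the inertia stack of an orbifold $\cX$, then there is an orbifold $\cX/N$ with the same coarse space. It is obtained by replacing each local presentation $[V/G_x]$ by $[(V/N_x)/(G_x/N_x)]$. A morphism from $\cX$ to an orbifold that kills $N$ descends to $\cX/N$, and so does a line bundle on which $N$ acts trivially.

\smallskip
The coarse space of a weighted blowing-up is the Proj of the invariants of its Rees algebra. So all modifications below induce projective morphisms of coarse spaces. We use these morphisms when we say that a point lies \emph{over} another.

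\subsection{Charts and centres}\label{subsec:charts}
Let $\cX$ be an nc orbifold with boundary $E$ (possibly empty), and let $x\in\cX$. By averaging, we can choose coordinates $(z,t,y)$ at $x$ on which $G_x$ acts linearly. The action permutes the lines $\IK z_b$, $b\in B_x$, and preserves each line $\IK t_j$ and the span of the $y_i$. (At a smooth point, $z$ is an auxiliary invariant coordinate that vanishes on $\cX$.) \'Etale locally on the coarse space, $\cX$ is then $[V/G_x]$, where
\[
V=\Big\{\prod_{b\in B_x}z_b=0\Big\}\subset\IA^{n+1}.
\]
We call this a \emph{chart} at $x$, and pass freely to invariant \'etale neighbourhoods of the origin. For $v\in V$, the group $G_v$ is the stabilizer of $v$ in $G_x$, and $B_v=\{b: z_b(v)=0\}$. The character of $G_v$ on the fibre of a line bundle is the restriction of that of $G_x$.

A \emph{centre} is a nowhere dense closed substack which, in suitable charts, is defined by some of the coordinates. It need not be smooth. Its blowing-up $\cX'$ is locally the strict transform of $V$ by the blowing-up of a coordinate subspace. So $\cX'$ is an nc orbifold, with boundary given by the strict transforms of the $E_j$ followed by the exceptional divisor. If $x'$ lies over $x$, then $G_{x'}\subset G_x$ and $B_{x'}\subset B_x$, compatibly with the actions.

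\subsection{Principalization}
A \emph{monomial} will mean a monomial in the $t_j$. The following proof goes one stratum at a time, as in \cite{BMmin} and \cite{BBR}. Its last step uses the blowings-up of the splitting theorem \cite[Thm.\,1.1]{BB}.

\begin{lemma}\label{lem:princ}
Let $\cI$ be an ideal on $\cX$ with nowhere dense zero set. There is a canonical sequence of blowings-up, with centres over this set, after which the pullback of $\cI$ is locally generated by a monomial.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the closed set where $\cI$ is not generated by a monomial. Let $k$ be the largest number of branches at a point of $\Sigma$, and write $S=S_k(\cX)$, also after blowing up. Points over $\Sigma$ have at most $k$ branches, so a closed subset of $S$ that lies over $\Sigma$ is closed in the orbifold. We use only such centres. By induction on $k$, it is enough to make $\cI$ monomial at all points of $S$.

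A connected component of $S$ on which $\cI$ vanishes lies in $\Sigma$. We blow up all such components; the points over them have fewer than $k$ branches.

At a point of $S$, now write $\cI=t^\alpha\cJ$ with $\alpha$ maximal. Since $V$ is Cohen--Macaulay, $\alpha_j$ is the least order of $\cI$ along the $k$ divisors $\{z_b=t_j=0\}$. Each of them contains $S\cap E_j$, so $\alpha_j$ is locally constant on $S\cap E_j$. Hence $\cJ|_S$ is a well-defined ideal on $S$, with zero set $S\cap\Sigma$. Apply (P) to this ideal. The centres are also centres in $\cX$, and we blow them up there. The pullback of $\cJ$ then restricts to a monomial ideal $(t^\beta)$ on $S$, whose zero set lies over $\Sigma$. So this pullback is contained in $(t^\beta,z)$, and contains an element $t^\beta+f$ with $f\in(z)$.

Finally, for each $j$ in turn, blow up each connected component of $S\cap E_j$ a total of $\beta_j$ times, where $E_j$ is replaced each time by the new exceptional divisor. Near $S$, the effect is to substitute $t^\beta z$ for $z$. The pullback of $\cJ$ becomes $(t^\beta)$, as required.
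\end{proof}

\subsection{Fractional blowing-up}\label{subsec:frac}
The next construction is a relative form of the familiar weighted blowing-up of a cyclic quotient singularity $\frac1m(a_1,\dots,a_l)$; cf.\ \cite{Fu}. For each $m$, fix a primitive $m$th root of unity $\ep=\ep_m$.

Let $Z$ be a centre, and let $g$ be a section of the inertia stack over $Z$. In particular, $g$ is central in $G_x$ for every $x\in Z$. Assume that $g$ has order $m>1$ and acts trivially on $B_x$, for all $x\in Z$. In a suitable chart at $x$,
\[
Z=\{u_1=\dots=u_l=0\},\qquad u_i\circ g=\ep^{a_i}u_i,\quad 1\le a_i\le m,
\]
where the $u_i$ are among the coordinates, and the other coordinates are $g$-invariant. We call the $a_i$ the \emph{weights}.

Let $\cF_d$ be the ideal generated by the products of the $u_i$ of total weight at least $d$. Suppose that $f$ vanishes on $Z$ and $f\circ g=\ep^bf$, with $1\le b\le m$. Then every term in the expansion of $f$ has positive weight congruent to $b$ mod $m$, so $f\in\cF_b$. Thus $\cF_d$ is generated by the products of such functions $f$ whose exponents $b$ add up to at least $d$. This description is independent of the chart. So the $\cF_d$ define a weighted blowing-up $\cX^+\to\cX$, with exceptional divisor $E^+$.

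Locally, $\cX^+=[V^+/(G_x\times\Gm)]$. Here $V^+$ is the strict transform of $V$ by the substitution $u_i=s^{a_i}u_i'$, where $u'\ne0$. The group $G_x$ fixes $s$ and acts on $u'$ as on $u$, while
\[
\tau\cdot(s,u_i')=(\tau^{-1}s,\,\tau^{a_i}u_i'),\qquad\tau\in\Gm.
\]
The central element $h=(g,\ep^{-1})$ multiplies $s$ by $\ep$ and fixes all other coordinates. It therefore generates an open and closed subgroup of the inertia stack, of order $m$ along $E^+$ and trivial elsewhere.

The \emph{fractional blowing-up} of $(Z,g)$ is the partial quotient $\cX'$ of $\cX^+$ by this subgroup. Its local presentation is obtained by replacing the coordinate $s$ by $s^m$, and the group by $(G_x\times\Gm)/\langle h\rangle$. So $\cX'$ is again an nc orbifold with boundary, and the complement of its exceptional divisor is $\cX\setminus Z$. In general, there is no morphism of orbifolds $\cX'\to\cX$.

\begin{lemma}\label{lem:frac}
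\begin{enumerate}
\item If $x'\in\cX'$ lies over $x\in Z$, and $u_i'(x')\neq0$, then $|G_{x'}|\le(a_i/m)|G_x|$.
\item Let $L$ be a line bundle on $\cX$ on which $g$ acts by $\ep^a$, where $0\le a<m$ is locally constant on $Z$. Then $L(-aE^+)$ descends to $\cX'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $\gamma\in G_x$, at most $a_i$ values of $\tau$ make $(\gamma,\tau)$ fix a given point with $u_i'\ne0$. Dividing by $\langle h\rangle$ gives (1). For (2), note that $h$ acts on $\cO(E^+)$ by $\ep$, and use (Q).
\end{proof}

\section{Minimal isotropy}\label{sec:min}

In this section, we prove Theorem \ref{thm:min} and its corollaries.

\subsection{Isotropy and monodromy}
A \emph{frame} on an orbifold is a finite list of line bundles on whose direct sum all isotropy groups act faithfully. It embeds every $G_x$ in a fixed torus $T$, compatibly with the inclusions $G_v\subset G_x$ in charts. For a subgroup $C\subset T$, the set $\cX^C:=\{x: C\subset G_x\}$ is closed. In a chart at one of its points, it is the fixed locus $V^C$. A frame pulls back to a frame by an ordinary blowing-up.

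\begin{lemma}\label{lem:frame}
Let $D$ be a union of components of the boundary. Suppose that a list of line bundles is a frame outside $D$, and includes $\cO(E_j)$ for each component $E_j$ of $D$. Then it is a frame. In particular, the $\cO(E_j)$ form a frame on a prepared model.
\end{lemma}

\begin{proof}
Suppose that $g\in G_x$ acts trivially on all the line bundles. Then it fixes the coordinates $t_j$ defining $D$, so it fixes a nearby point $v\notin D$. It acts trivially on the fibres at $v$ too, so $g=1$.
\end{proof}

\begin{lemma}\label{lem:mono}
Let $\cX$ be an nc model of $(X,U)$, and let $a\in X$.
\begin{enumerate}
\item Every monodromy pair $(A,B)$ at $a$ satisfies $(A,B)\preceq(G_x,B_x)$, for some $x$ over $a$.
\item Suppose that $\cX$ is prepared, $x$ lies over $a$, and $G_x$ acts faithfully on $B_x$. Then $(G_x,B_x)\preceq(A,B)$, for some monodromy pair at $a$.
\end{enumerate}
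\end{lemma}

\begin{proof}
(1) Take $K$ and $v$ as in Definition \ref{def:mono}. The valuation ring $R$ of the fixed field of $I_v$ is strictly henselian. By properness, $\mathrm{Spec}\,R$ maps to the coarse space of $\cX$, with closed point going to a point $x$ over $a$. This morphism lifts to the \'etale neighbourhood $V/G_x$ given by a chart. Its generic point lies over $U$, where $V\to V/G_x$ is a $G_x$-torsor. A lifting of the geometric generic point to $V$ thus gives a homomorphism $\rho:I_v\to G_x$. It identifies $B$ with the set of branches of $V$ through the lifted point, and $I_v$ acts on this subset of $B_x$ through $\rho$. Take $H=\rho(I_v)$.

(2) By Lemma \ref{lem:frame}, $G_x$ is abelian, so we can assume that it acts diagonally on the coordinates $(t,y)$ of the stratum $\{z=0\}$. Let $M$ be the field of fractions of $\IK[\![t,y]\!]$. Since $U$ is dense in the stratum, $M^{G_x}$ contains the function field $K$ of a component of $S_k(U)$, where $k=|B_x|$. The covering by branches splits over $M$, and $G_x$ permutes its sheets as it permutes $B_x$. So $G_x$ embeds in $\Gal(K'/K)\subset\Sym(B_x)$, where $K'\subset M$ is the splitting field.

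The lexicographic monomial valuation of $M$ is $G_x$-invariant, and has residue field $\IK$ and centre $a$. Extend its restriction to $K'$ to a valuation $v$ of $\overline K$. The image of $I_v$ in $\Gal(K'/K)$ is the stabilizer of $v|_{K'}$, so it contains $G_x$.
\end{proof}

\subsection{Removal of a subgroup of prime order}
The following lemma is a simple case of relative destackification, in the spirit of \cite{Be}, \cite{BR}. We give a direct proof, since $\cX$ is singular and its branches are not ordered.

\begin{lemma}\label{lem:remove}
Let $\cX$ be a prepared model with a frame, and let $C\subset T$ have prime order. Let $F$ be a union of connected components of $\cX^C$, such that $C$ acts trivially on $B_x$ for all $x\in F$. Then a sequence of fractional blowings-up with centres over $F$ gives a prepared model $\cX'$ with the following properties.
\begin{enumerate}
\item If $x'$ lies over $x\in F$, then $G_{x'}\subset G_x/C$ and $B_{x'}\subset B_x$, compatibly with the actions.
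\item $\cX'$ has a frame whose restriction to $\cX\setminus F$ is the given frame followed by trivial line bundles.
\end{enumerate}
\end{lemma}

\begin{proof}
The subgroup of the inertia stack that equals $C$ over $F$, and is trivial elsewhere, is open and closed. Let $\cY$ be the partial quotient. Its branches at $x$ are still indexed by $B_x$.

We construct prepared models $\cX_i$, with morphisms $\varphi_i:\cX_i\to\cY$ that are injective on the branches at each point, and with line bundles $L_i$ on which the groups
\[
N_x:=\ker(G_x\to G_{\varphi_i(x)})
\]
act faithfully. Begin with $\cX_0=\cX$ and the first line bundle of the frame on which $C$ acts nontrivially.

Given $\cX_i$, the groups $N_x$ are cyclic and act trivially on branches. In a chart at $x$, we have $N_v=N_x\cap G_v$. Let $m$ be the largest order of the $N_x$, and suppose that $m>1$. On $Z=\{x:|N_x|=m\}$, let $g$ be the generator of $N_x$ that acts on $L_i$ by $\ep$. Locally $Z=V^g$, so $Z$ is a centre over $F$ with all weights less than $m$.

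Let $\cX_{i+1}$ be the fractional blowing-up of $(Z,g)$. The morphism $\cX_i^+\to\cY$ kills $h$, so it descends to $\varphi_{i+1}$. By Lemma \ref{lem:frac}, $L_i(-E^+)$ descends to a line bundle $L_{i+1}$. At a point over $Z$, the new kernel lies in
\[
(\langle g\rangle\times\Gm)/\langle h\rangle\cong\Gm,
\]
which acts faithfully on $L_{i+1}$. If $u_j'\ne0$ at this point, then the kernel lies in $\mu_{a_j}$, so it has order less than $m$.

After finitely many steps all kernels are trivial, and (1) follows. For (2), extend the line bundles of the frame by Lemma \ref{lem:frac}(2), add those of the new boundary components, and apply Lemma \ref{lem:frame}.
\end{proof}

\subsection{Separation of fixed loci}
Lemma \ref{lem:remove} requires $C$ to act trivially on the branches along an entire connected component of its fixed locus. We now show that, after blowing up, it is enough to check this at one point downstairs.

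Let $\cX$ be a prepared model with a frame. Consider the ideal given in charts by
\[
\cJ=\prod_{b\in B_x}(z_b,\ t_1\cdots t_r),
\]
where $t_1\cdots t_r=0$ is the equation of $E$. It is well-defined, because $(z_b)$ is the ideal of the branch $b$. Its zero set is $E$. Let $\pi:\widehat\cX\to\cX$ be the principalization of $\cJ$ given by Lemma \ref{lem:princ}. Then $\widehat\cX$ is a prepared model, and we give it the pulled-back frame.

\begin{lemma}\label{lem:sep}
Let $C\subset T$ have prime order, and let $F$ be a connected component of $\widehat\cX^C$. If $C$ acts trivially on $B_{\pi(x)}$ for some $x\in F$, then $C$ acts trivially on $B_x$ for every $x\in F$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:frame}, there is a component $D$ of the boundary of $\widehat\cX$ such that $C$ acts nontrivially on $\cO(D)$ at some point of $F$. This then holds at all points of $F$, so $F\subset D$.

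Let $x\in D$. The local irreducible components of $D$ at $x$ are its intersections $D_c$ with the branches $c\in B_x$. We claim that, for each $b\in B_{\pi(x)}$, the function $z_b\circ\pi$ vanishes identically on all of the $D_c$ or on none of them.

Indeed, the pullback of $\cJ$ is invertible, so the pullback of its factor $(z_b,t_1\cdots t_r)$ is generated by a function $f_b$ that divides a monomial. Since $\pi(D)\subset E$, the function $z_b\circ\pi$ vanishes on $D_c$ if and only if $f_b$ does. On each branch $c$, $f_b$ is a unit times a monomial. The exponents can be read off from the restriction to the stratum through $x$, which lies in every branch. So they do not depend on $c$, and the claim follows.

Let $B_x^D$ be the set of $b\in B_{\pi(x)}$ such that $z_b\circ\pi$ vanishes on $D$ near $x$. By the claim, $B_v^D=B_x^D$ for all $v\in D$ near the origin in a chart at $x$. If $b\in B_x$, then $z_b\circ\pi$ vanishes on $D_b$, so the claim also gives
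\[
B_x\subset B_x^D\subset B_{\pi(x)}.
\]
The set of $x\in F$ such that $C$ acts trivially on $B_x^D$ is therefore open and closed in $F$. It is nonempty by the second inclusion, so it equals $F$. The first inclusion gives the result.
\end{proof}

\begin{proposition}\label{prop:round}
From any prepared model $\cX$, we can obtain a prepared model $\cX'$, by ordinary and fractional blowings-up, such that, whenever $x'$ lies over $x$,
\begin{enumerate}
\item $(G_{x'},B_{x'})\preceq(G_x,B_x)$;
\item $|G_{x'}|<|G_x|$, unless $G_x$ acts faithfully on $B_x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give $\cX_0=\cX$ the frame $(\cO(E_j))$, with torus $T$. Let $C_1,\dots,C_q$ be the subgroups of $T$ of prime order that lie in some $G_x$; there are finitely many. We construct prepared models $\cX_1,\dots,\cX_q=\cX'$ with frames. The torus of each frame is the product of $T$ with another torus, and we regard $C_i$ as a subgroup of the first factor.

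Given $\cX_{i-1}$, form $\widehat\cX_{i-1}$. Let $F_i$ be the union of those connected components of $(\widehat\cX_{i-1})^{C_i}$ at every point of which $C_i$ acts trivially on branches. Apply Lemma \ref{lem:remove} to $F_i$ to get $\cX_i$. Property (1) holds at each step.

Let $x'\in\cX'$ have images $x_i\in\cX_i$ and $\hat x_i\in\widehat\cX_i$, with $x_0=x$. Suppose that $|G_{x'}|=|G_x|$. Then $\hat x_{i-1}\notin F_i$ for every $i$, since otherwise the order would drop at the $i$th step. Near these points, therefore, we have made only ordinary blowings-up. So all their isotropy groups equal $G_x$, as subgroups of $T$, and their sets of branches are subsets of $B_x$.

If $C_i\subset G_x$, then $\hat x_{i-1}$ lies in $(\widehat\cX_{i-1})^{C_i}\setminus F_i$. By Lemma \ref{lem:sep}, $C_i$ acts nontrivially on $B_{x_{i-1}}$, hence on $B_x$. So the kernel of the action of $G_x$ on $B_x$ has no subgroup of prime order, and is trivial.
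\end{proof}

\subsection{Proofs of the theorem and its corollaries}

\begin{proof}[Proof of Theorem \ref{thm:min}]
The converse assertion is Lemma \ref{lem:mono}(1). For the construction, apply (R) to $X$, and then apply Lemma \ref{lem:princ} to the ideal of the complement of $U$, beginning with empty boundary. We get a prepared model $\cX_0$. Let $M$ be the largest order of its isotropy groups. Apply Proposition \ref{prop:round} $M$ times, to get $\cX_1,\dots,\cX_M$.

Let $x_M\in\cX_M$ have images $x_i\in\cX_i$ and $a\in X$. The order of $G_{x_i}$ cannot drop $M$ times, so some $G_{x_i}$ acts faithfully on $B_{x_i}$. By Lemma \ref{lem:mono}(2),
\[
(G_{x_M},B_{x_M})\preceq(G_{x_i},B_{x_i})\preceq(A,B)
\]
for a monodromy pair at $a$. So $\cX=\cX_M$ satisfies (1). Further applications of Lemma \ref{lem:remove} preserve (1).

Suppose that (2) fails. Then $\cX^C$ contains a divisor, for some $C$ of prime order in the torus of the frame $(\cO(E_j))$. Such a divisor lies in $E$, so in a chart $V^C$ contains some $\{z_b=t_j=0\}$. It follows that $C$ preserves every branch, and that $V^C$ is either $\{z_b=t_j=0\}$ or $V\cap\{t_j=0\}$. Hence the codimension one part $F$ of $\cX^C$ is open and closed in $\cX^C$, and we can apply Lemma \ref{lem:remove} to it.

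To see that this process ends, let $\nu_m$ be the number of connected components of $\{x:|G_x|=m\}$. In a chart at $x$, this set is $V^{G_x}$, so $F$ meets it in a union of connected components. If $m$ is the largest order of an isotropy group on $F$, then $\nu_m$ decreases, and $\nu_{m'}$ is unchanged for $m'>m$. So we reach (2) after finitely many steps.

Finally, (R) and Lemma \ref{lem:princ} are canonical. Each later step is determined by the ordered boundary, the line bundles already constructed, and a chosen subgroup of a torus. By induction, all centres and line bundles are invariant under the automorphisms of $(X,U)$. This gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:list}]
(1) Neither $\ell$ nor $r$ increases on passing to a subquotient. So it is enough to show that $A\in\cA_{n,p}$, for every monodromy pair $(A,B)$ with $k=|B|\le p$.

Let $\Gamma$ be the value group of $v|_K$. Its rational rank is at most $n+1-k$. In residue characteristic zero, $I_v$ is the character group of $(\Gamma\otimes\IQ)/\Gamma$ \cite[Ch.\,5]{EP}. So $A$ is abelian and $r(A)\le n+1-k$. If $A_j$ is the image of $A$ in the permutation group of its $j$th orbit, then $|A_j|$ is the size of that orbit. Since $A\subset\prod A_j$, we get $\ell(A)\le\sum\ell(A_j)\le\sum|A_j|=k$.

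(2) Write $A=\IZ_{d_1}\times\dots\times\IZ_{d_r}$, with $r=r(A)$. Let $X$ be defined by the product of circulant determinants
\[
\prod_{i=1}^r\ \prod_q\ \prod_{\zeta^q=1}\ \Big(\sum_{j=0}^{q-1}\zeta^jw_i^{j/q}x_{iqj}\Big),
\]
where $q$ runs over the maximal prime powers dividing $d_i$. This polynomial involves $\ell(A)+r\le n+1$ variables. Along $\{x=0,\ w_1\cdots w_r\ne0\}$, $X$ is nc with $\ell(A)\le p$ branches. The splitting field is generated by the $w_i^{1/d_i}$. Its Galois group is $A$, and preserves a lexicographic monomial valuation centred at the origin. So $A$ is a local monodromy group, and Lemma \ref{lem:mono}(1) applies. (For trivial $A$, take a hyperplane.)

(3) Let $\theta=60^{1/13}=1.370\ldots$. For $q=2,3,4,5$, the values of $q/\theta^q$ are approximately $1.07$, $1.17$, $1.13$, $1.04$, and $q/\theta^q<1$ for $q\ge7$. So $d/\theta^{\ell(\IZ_d)}$ is largest for $d=4\cdot3\cdot5$, where it equals $\theta$. Hence
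\[
|A|=\prod d_i\le\theta^{\ell(A)+r(A)}\le\theta^{n+1}.
\]
For $A=\IZ_{60}^r$, we have $\ell(A)+r(A)=13r$.
\end{proof}

Corollary \ref{cor:criteria}(1) is immediate from Theorem \ref{thm:min}. We prove its second part after Lemma \ref{lem:canonical} below.

\section{Partial desingularization preserving small quotients}\label{sec:closed}

In this section, we prove Theorem \ref{thm:closed}. The open set to be preserved now has nontrivial isotropy. The main point is that an isotropy group on the boundary need only exceed a nearby group in the open set by a factor depending on $n$.

\subsection{The orbifold of a variety with small quotient singularities}
The following lemma extends a construction of Vistoli \cite[Prop.\,2.8]{Vi} to quotients of normal crossings.

\begin{lemma}\label{lem:canonical}
A variety $Y$ whose singularities are small quotients $V/G$ is the coarse space of an nc orbifold with charts $[V/G]$. The isotropy is trivial over $Y^\nc$.
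\end{lemma}

\begin{proof}
We work with henselizations at the origin, and write $V_b$ for the branches of $V$. First suppose that $V/G$ is nc, so that its irreducible components are smooth. The quotient morphism is \'etale at the generic point of $\{z=0\}$, which lies on every branch. So no two branches map to the same component; i.e., $G$ preserves each $V_b$. Then $V_b/G$ is smooth, and $G$ acts on $V_b$ faithfully and without reflections. Hence $G=1$, by purity of the branch locus.

In general, it follows that the inverse image $V^\circ$ of the nc locus of $V/G$ is the set where $G$ acts freely. We claim that $V^\circ$ is simply connected. Each $V_b\cap V^\circ$ is simply connected, by purity. So a finite \'etale covering of $V^\circ$ has a section over each $V_b\cap V^\circ$, with a prescribed value at the generic point of $\{z=0\}$. These sections agree on the pairwise intersections, which are irreducible and contain that point. They therefore glue, and the claim follows.

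Thus $V^\circ$ is the universal covering of the nc locus of $V/G$, with group $G$. Moreover, $\cO(V)=\cO(V^\circ)$, since $V$ is Cohen--Macaulay and $V\setminus V^\circ$ has codimension at least two. So $V\to V/G$ is determined by the singularity, up to an isomorphism that is unique modulo $G$. The stacks $[V/G]$ therefore glue over $Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:criteria}(2)]
The normalization of a small quotient $V/G$ has components $V_b/G_b$, where $G_b$ is the stabilizer of $b$. By purity, it is smooth if and only if $G$ acts freely on the branches. If $(G',B')\preceq(G,B)$ and $G$ acts freely on $B$, then $G'$ acts freely on $B'$. So the condition is sufficient by Theorem \ref{thm:min}, and necessary by Lemmas \ref{lem:canonical} and \ref{lem:mono}(1).
\end{proof}

\subsection{Bounding the isotropy on the boundary}
Let $\cX$ be an nc orbifold with boundary $E$. The line bundles $\cO(E_j)$ define homomorphisms $\chi:G_x\to T$ to a torus, which need no longer be injective. Set $H_x:=\ker(\chi|_{G_x})$.

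By Jordan's theorem, there is an integer $J\ge n+1$ such that every finite subgroup of $\mathrm{GL}_n(\IK)$ has a normal abelian subgroup of index at most $J$. Put
\[
e:=J!,\qquad \Lambda:=e\cdot n!,\qquad c_n:=\Lambda^{n^3}.
\]

\begin{proposition}\label{prop:index}
Suppose that the action in the charts is small at all points of $\cU=\cX\setminus E$. Then, after finitely many fractional blowings-up with centres in the boundary, the action is small everywhere, and $[G_x:H_x]\le c_n$ for all $x$.
\end{proposition}

\begin{proof}
Since $\cU$ is dense in every stratum, $G_x$ acts faithfully on the stratum $\{z=0\}$ in each chart. In particular, $G_x$ embeds in $\mathrm{GL}_n(\IK)$. This remains true after blowing up.

\smallskip\noindent
\emph{Step 1. A stratification.} In a chart at $x$, let $W$ be the fixed subspace of $H_x$ in $\{z=0\}$, and set $\de(x):=\dim W$. At a nearby point $v$, we have $H_v=H_x\cap G_v$, and the corresponding subspace contains both $W$ and $v$. So $\de(v)\ge\de(x)$, with equality if and only if $v\in W$. Hence
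\[
\Sigma_\de:=\{x:\de(x)=\de\}
\]
is smooth and locally equal to $W$. Its closure adds only points with smaller $\de$. Since $W$ contains the $t$-axes, $\cU$ is dense in $\Sigma_\de$.

\smallskip\noindent
\emph{Step 2. A decreasing invariant.} Consider a pair $(Z,g)$ as in \S\ref{subsec:frac}, with $\emptyset\ne Z\subset E$. Let $\de$ be the least value of $\de(x)$ on $Z$. We call $(Z,g)$ \emph{reducing} if $W^g\subset Z$ in a chart at each point of $Z\cap\Sigma_\de$. We claim that every sequence of fractional blowings-up of reducing pairs is finite.

Let $x'$ lie over $x\in Z$. By Step 1, $x'$ is a limit of points of $\cU$ with invariant $\de(x')$. So $\de(x')\ge\de(x)\ge\de$. If $\de(x')=\de$, then these points of $\cU$ lie in $W$, so $x'$ lies on the strict transform of $W$. A coordinate $u_i$ whose weight is the order of $g$ is a $g$-invariant linear form that vanishes on $W^g$. It therefore vanishes on $W$, and $u_i'(x')=0$. By Lemma \ref{lem:frac}(1), $|G_{x'}|<|G_x|$.

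Let $\nu_{\de,m}$ be the number of connected components of $\{x\in\Sigma_\de:|G_x|=m\}$. In a chart at $x$, this set is $W^{G_x}$, so $Z$ meets it in a union of connected components. Take for $m$ the largest order of an isotropy group on $Z\cap\Sigma_\de$. Then $\nu_{\de,m}$ decreases, while $\nu_{\de',m'}$ is unchanged if $\de'<\de$, or if $\de'=\de$ and $m'>m$. Since $0\le\de\le n$, the claim follows.

We can thus assume that there is no reducing pair. We will show that $\cX$ then has the required properties.

\smallskip\noindent
\emph{Step 3. The action is small.} Suppose that $g\ne1$ fixes a divisor in a chart. The divisor lies in $E$, so we can take it to be $\{z_b=t_j=0\}$. Then $g$ preserves every branch, and acts on the stratum $\{z=0\}$ by multiplying $t_j$ by some $\lambda\ne1$ and fixing the other coordinates.

Let $Z$ be the set of all points whose isotropy group has an element that fixes a local component of $E_j$ and acts on $\cO(E_j)$ by $\lambda$. This element is unique, because its action on the stratum is prescribed. So it defines a section $g$ over $Z$. The set $Z$ is closed. Locally it equals $V^g$, which is either $\{z_b=t_j=0\}$ or $V\cap\{t_j=0\}$. So $(Z,g)$ is reducing, a contradiction.

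\smallskip\noindent
\emph{Step 4. The bound.} We show, by induction on $\de=\de(x)$, that every element of $\chi(G_x)$ has order at most $\Lambda^{n\de}$. This is enough, because $\chi(G_x)$ embeds in $\Gm^n$. If $\de=0$, then $x\notin E$ and $\chi(G_x)$ is trivial.

Suppose that $\de>0$ and that $a_0\in\chi(G_x)$ has order greater than $\Lambda^{n\de}$. The group $\chi(G_x)=G_x/H_x$ acts on $W$. The fixed subspaces of the elements $a_0^{\Lambda^i}$ increase with $i$. So for some $i\le n$, the element $a=a_0^{\Lambda^i}$ satisfies
\[
W^a=W^{a^\Lambda}.
\]
The order of $a$ exceeds $\Lambda^{n(\de-1)}$. In particular, $a$ acts nontrivially on some $t_j$, so $W^a\neq W$.

Let $Z$ be the connected component through $x$ of $\{v\in\Sigma_\de:a\in\chi(G_v)\}$. The condition $a\in\chi(G_v)$ is closed. By induction, it fails wherever $\de(v)<\de$. So $Z$ is closed in $\cX$. In a chart at $v\in Z$, it equals $W^a$, which is the fixed subspace in $\{z=0\}$ of the normal subgroup $G_v':=\chi^{-1}\langle a\rangle$ of $G_v$. Thus $Z$ is a centre in $E$, and the groups $G_v'$ form a local system on $Z$.

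Let $A_v$ be the subgroup generated by the $e$th powers of the elements of $G_v'$. By the choice of $e$, it is abelian and acts trivially on $B_v$. The $A_v$ again form a local system, which acts faithfully on the tangent bundle of the nc stratum containing $Z$. At most $n$ characters occur in this representation. They generate the character group, and are permuted by monodromy. So the monodromy group $\Pi\subset\mathrm{Aut}(A_x)$ of the local system has order dividing $n!$. Moreover, $\Pi$ preserves $\chi$.

Choose $\gamma\in G_x$ with $\chi(\gamma)=a$, and set
\[
g:=\prod_{\pi\in\Pi}\pi(\gamma^e)^{n!/|\Pi|}.
\]
Then $g$ is $\Pi$-invariant, so it extends to a section over $Z$, and $\chi(g)=a^\Lambda$. At $x$, we have $W^g=W^a$; in particular, $g\neq1$. The dimensions of $W^a\subset W^g$ are constant along the connected set $Z$, so equality holds at all its points. Thus $(Z,g)$ is reducing, a contradiction.
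\end{proof}

\subsection{The finite list}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
For a point $v$ of an nc orbifold, let $d(v)$ be the dimension of the fixed subspace of $G_v$ in the stratum $\{z=0\}$ of a chart at $v$. Fix $c\ge c_n$. Let $\cS$ consist of the small quotients $V/G$ such that
\begin{equation}\label{eq:list}
|G_v|\le c^{\,n-d(v)}\qquad\text{for all }v\in V.
\end{equation}
The groups have order at most $c^n$, and each has finitely many actions of the kind described in \S\ref{subsec:charts}, up to a change of coordinates. So $\cS$ is finite. It contains all normal crossings. It also contains all neighbours of its members, so $X^{\cS}$ is open. Since $d(v)<n$ whenever $G_v\ne1$, any given small quotient belongs to $\cS$ for $c$ large enough.

Let $\cU$ be the orbifold of $X^{\cS}$ given by Lemma \ref{lem:canonical}. A separated Deligne--Mumford stack of finite type in characteristic zero is a dense open substack of a proper one \cite{Ry}; see also \cite[\S2]{W}. Taking the closure of the graph of $\cU\to X$, we get an orbifold $\cY$, proper over $X$, in which $\cU$ is dense. Since $\cU$ is proper over $X^{\cS}$, it is the full inverse image of $X^{\cS}$. The coarse space of $\cY$ is dominated by a blowing-up $X_1\to X$ with centre outside $X^{\cS}$ \cite[Cor.\,5.7.12]{RG}. Replace $\cY$ by the closure of $\cU$ in $\cY\times_XX_1$. Its coarse space is now finite over $X_1$, hence projective over $X$.

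Apply (R), then Lemma \ref{lem:princ} to the ideal of the complement of $\cU$, and then Proposition \ref{prop:index}. We get an nc orbifold $\cX$ with boundary $E=\cX\setminus\cU$, in which all actions are small. Its coarse space $X'$ is projective over $X$, and $X'\to X$ is an isomorphism over $X^{\cS}$. It remains to check \eqref{eq:list} at each $x\in\cX$.

In a chart at $x$, a general point $v$ of $W=\{z=0\}^{H_x}$ lies in $\cU$. It has $G_v=H_x$ and $d(v)=\de(x)$. So $|H_x|\le c^{\,n-\de(x)}$. If $G_x=H_x$, then $d(x)=\de(x)$, and we are done. Otherwise, $G_x$ acts nontrivially on some $t_j$, so $d(x)\le\de(x)-1$, and
\[
|G_x|\le c_n|H_x|\le c^{\,n-\de(x)+1}\le c^{\,n-d(x)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nosmallest}]
In dimension three, both versions of the problem are solved by the list of Theorem \ref{thm:closed}. By \cite[Thm.\,1.14]{BMmin} and \cite{BLM}, both are also solved by the list consisting of normal crossings and the hypersurface singularities
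\begin{gather*}
z^2+xy^2,\qquad x(z^2+wy^2),\qquad z^2+(y+2x^2)(y-x^2)^2,\\
z^2+y(wy+x^2)^2,\qquad z^3+wy^3+w^2x^3-3wxyz.
\end{gather*}
All of these have smooth normalization. (For the last, it is $\{z+vy+v^2x=0\}$, where $w=v^3$. In the other cases, $z^2+fg^2=0$ has normalization $v^2+f=0$.)

A solution contained in both lists would therefore consist of small quotients with smooth normalization. But the variety of Example \ref{ex:prod} has a monodromy pair whose action is not free. By Corollary \ref{cor:criteria}(2), it has no modification preserving normal crossings with only such singularities.
\end{proof}

\end{document}
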